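\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the size of the singular set formed by mean convex mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider the mean curvature flow (MCF) of a compact mean convex domain $K\subset\R^{n+1}$, through all of its singularities. The singular set is known to have dimension at most $n-1$, and the curvature is known to lie in $L^p$ of space-time for $p<3$. A collapsing tube shows that both statements are sharp. We prove that both improve as soon as the topology of $K$ excludes such a tube. If $H_{n-1}(K;\mathbb{Z}_2)=0$, then the singular set has bounded $(n-2)$-dimensional Minkowski content, and the curvature is bounded in $L^{3+\gamma}$ for some $\gamma>0$. These are a priori estimates: they depend only on $n$ and on the diameter and the reach of $\partial K$. In particular, a mean convex sphere of bounded geometry in $\R^3$ forms a bounded number of singularities. We make no genericity, symmetry or Type I assumption.

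\tableofcontents

\section{Introduction}
Let $K\subset\R^{n+1}$, $n\ge2$, be a compact domain whose boundary is smooth and has mean curvature $H\ge0$. Under MCF,
\[
\partial_tX=-H\mathbf{n},
\]
the boundary moves inward. The level set flow continues this motion through singularities, as a nested family of compact sets $K_t$ with boundaries $M_t$. Each $x\in K$ is reached at one time $u(x)$, so we regard the singular set $\cS$ as a subset of $K$. Every singularity is modelled on a shrinking sphere or cylinder $\R^p\times\Sp^{n-p}$, see \cite{W2,HK}.

We ask how large $\cS$ can be, and how strongly the curvature can concentrate. If one uses only the list of models, the answer is dictated by $\R^{n-1}\times\Sp^1$. Its singular set has dimension $n-1$, and $\iint|A|^3$ diverges on it. But a model does not say whether the points along its axis really become singular.

Zhou Gang \cite{G} studied this question for $\R\times\Sp^3$. Under a Type I assumption he proved that a neckpinch degenerating to finite order is isolated, and he conjectured that otherwise a whole piece of the neck collapses at once. Recently Fang, Han and Wang \cite{FHW} proved this alternative for mean convex flows at all singularities with one-dimensional axis. In particular a mean convex sphere in $\R^3$ has finitely many singularities.

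Two problems remain. One is to treat axes of dimension at least two, which was postponed in \cite{G}. There a singularity of finite order need not be isolated, and singularities of other types may come arbitrarily close to it. The other is to obtain estimates in terms of the initial hypersurface. We prove that, if $H_{n-1}(K;\mathbb{Z}_2)=0$, then
\begin{align}\label{eq:intro}
\mathcal{H}^{n-2}(\cS)+\sup_t\int_{M_t}|A|^{1+\gamma}+\int_0^\infty\!\!\int_{M_t}|A|^{3+\gamma}\le C,
\end{align}
where $C$ and $\gamma>0$ depend only on $n$ and on the diameter and reach of $\partial K$. The precise statement, which also covers $(k+1)$-convex domains, is Theorem \ref{THM:main}.

We now describe the main steps. Let $k$ be the largest possible dimension of an axis. We show that, seen from any singular point $x$, the range of scales splits into a bounded number of intervals. Each interval is either short, or has a fixed $(k-1)$-plane onto which the vectors from $x$ to the other singular points project nondegenerately. A covering lemma converts this into a measure estimate. The difficult scales are those at which the flow resembles $\R^k\times\Sp^{n-k}$, because there we must gain one dimension.

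At these scales we attach to each cross-section, with axial position $z\in\R^k$, the time $T(z)$ at which the best fitting cylinder would vanish. Singular points turn out to be approximate critical points of $T$. The function $T$ extends holomorphically in $z$, and it changes very little as the flow evolves. There are three things to show.
\begin{itemize}
\item[(A)] Either a component collapses onto a closed $k$-manifold, or at some time a Taylor coefficient of $T$ is much larger than all later errors. The second condition concerns a single time slice, so it passes to all nearby points of all nearby flows. This is the source of the uniformity in \eqref{eq:intro}.
\item[(B)] From then on $T$ is described by a homogeneous polynomial whose degree can only decrease. The critical set of such a polynomial misses a cone, and this gains the dimension.
\item[(C)] In degree two the errors eventually stop being summable. There the Hessian obeys $\dot B=-B^2+O(|B|^3)$, and we show that the cone has to be changed at most once.
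\end{itemize}

Next we compare with earlier work. White \cite{W1} proved that $\cS$ has dimension at most $n-1$. Colding and Minicozzi \cite{CM} proved rectifiability and finiteness of the $(n-1)$-dimensional measure, and Fang and Li \cite{FL} proved uniform volume estimates in that dimension. Sun, Wang and Xue \cite{SWX2} showed that, apart from a set of lower dimension, each cylindrical stratum lies locally in a $C^{2,\alpha}$ submanifold. Curvature estimates below the cylindrical exponents are due to Cheeger, Haslhofer and Naber \cite{CHN}. Endpoint estimates were obtained for two-convex flows in \cite{GH}, and for surfaces in \cite{HJ}. Generic flows have finitely many singularities \cite{DHS}. The Euclidean metric matters here: in smooth metrics close to it, any closed subset of the axis can be the first singular set \cite{Ts}.

Several of our tools come from other papers. Support functions of cross-sections, their holomorphic extension, and the alternative in (A) for a single flow are in \cite[Sections 5--7]{FHW}. We prove the versions we need, the last one by a different argument. The complex change of variables is Angenent's \cite{An}. The equation in (C) goes back to Filippas and Liu \cite{FiL}; for MCF see \cite{G,SWX2,DZ}. In deriving it we use a non-concentration estimate in the spirit of \cite{SWX1}, and we exclude unstable modes through ancient limits as in \cite{FHW}. The passage from a decreasing degree to a measure bound follows the idea of Naber and Valtorta \cite{NV}.

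Our constants come from compactness and are not explicit. We do not decide whether there are finitely many singular times when $k\ge2$.

The results are stated in Section \ref{sec:main}. They are reformulated as Proposition \ref{prop:local} in Section \ref{sec:reform}, and deduced from it in Section \ref{sec:global}. That proposition is proved in Section \ref{sec:local}, by assuming three further propositions whose proofs occupy Sections \ref{sec:dich}--\ref{sec:normal}.

We write $a\lesssim b$ for $a\le Cb$ when $C$ does not depend on the point, the scale, or the member of the sequence of flows under consideration. The ball $\B(z,R)$ is real or complex according to the context. The norm of a homogeneous polynomial is its supremum on the complex unit ball.

\section{Main Theorem}\label{sec:main}
Fix $1\le k\le n-1$ and $D_0>0$. We consider compact smooth domains $K\subset\R^{n+1}$ such that
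\begin{align}\label{eq:geom}
\begin{split}
&\operatorname{diam}K\le D_0,\ \text{and every point of $\partial K$ is touched by a unit ball}\\
&\text{from the inside and by a unit ball from the outside,}
\end{split}
\end{align}
and whose principal curvatures $\lambda_1\le\dots\le\lambda_n$ satisfy
\begin{align}\label{eq:kconv}
\lambda_1+\dots+\lambda_{k+1}\ge0.
\end{align}
For $k=n-1$ this is mean convexity. Every smooth compact domain satisfies \eqref{eq:geom}, for some $D_0$, after a dilation. For $r>0$ define
\[
\cS_r:=\cS\cup\{x\in K\setminus\cS\mid H(x)\ge1/r\}.
\]

\begin{theorem}\label{THM:main}
There are constants $C$ and $\gamma>0$, depending only on $n$ and $D_0$, such that the following hold whenever $K$ satisfies \eqref{eq:geom}, \eqref{eq:kconv} and $H_k(K;\mathbb{Z}_2)=0$.
\begin{itemize}
\item[(A)] For $0<\rho\le1$, the singular set can be covered by $C\rho^{1-k}$ balls of radius $\rho$. In particular $\mathcal{H}^{k-1}(\cS)\le C$.
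\item[(B)] For $0<r\le1$, the set $\cS_r$ can be covered by $Cr^{2\gamma-k}$ balls of radius $r$.
\item[(C)] With the integrals taken over the regular part,
\[
\sup_t\int_{M_t}|A|^{n-k+\gamma}+\int_0^\infty\!\!\int_{M_t}|A|^{n-k+2+\gamma}\le C.
\]
\end{itemize}
\end{theorem}

The case $n=2$, $k=1$ reads as follows.

\begin{corollary}
The flow of a mean convex sphere in $\R^3$ satisfying \eqref{eq:geom} has at most $C(D_0)$ singular points, and hence at most $C(D_0)$ singular times.
\end{corollary}

The topological hypothesis cannot be dropped, since a thin tube around a round $\Sp^k$ collapses onto a $k$-sphere. For a single flow, such a collapse is the only obstruction to (A).

\begin{theorem}\label{THM:sec}
If $K$ satisfies \eqref{eq:kconv}, then $\cS$ is the disjoint union of finitely many closed real analytic $k$-manifolds, on each of which $u$ is constant, and of a compact set that can be covered by $C(K)\rho^{1-k}$ balls of radius $\rho$ for every $\rho\in(0,1]$.
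\end{theorem}

\section{Reformulation of Theorem \ref{THM:main}}\label{sec:reform}
We argue by compactness, so we fix a sequence of domains $K^\nu$ satisfying \eqref{eq:geom} and \eqref{eq:kconv}. They flow with bounded curvature for a time $t_1(n)>0$. After translating and passing to a subsequence, the flows converge smoothly on $(0,t_1]$. Each boundary component has a strictly convex point, so the strong maximum principle makes \eqref{eq:kconv} strict, also in the limit. We restart the clock at $t_1$. Thus $K^\nu\to K^\infty$ smoothly, and $K$ will denote any $K^\nu$ with $\nu\le\infty$.

We use the following known facts, see \cite{W1,W2,W3,HK,CHN} for the first two and \cite{Hu,St} for the third.
\begin{itemize}
\item[(F1)] The flows are Brakke flows with uniformly bounded area ratios. At regular points $|A|\lesssim H\lesssim\lambda_1+\dots+\lambda_{k+1}$ and $H>0$. As $\nu\to\infty$ the arrival times converge uniformly, and the flows converge as Brakke flows. The convergence is smooth near regular points of the limit.
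\item[(F2)] Any sequence of parabolic dilations about points of these flows, with factors tending to infinity, subconverges to an ancient noncollapsed flow of convex sets. Before its extinction time the limit is smooth, and the convergence is smooth with multiplicity one. The limit is a static half space or sweeps out all of $\R^{n+1}$. If it shrinks self-similarly and is not flat, it is a round $\R^p\times\Sp^{n-p}$ with $0\le p\le k$.
\item[(F3)] The Gaussian density
\[
\Theta(x,s):=(4\pi s^2)^{-n/2}\int_{M_{u(x)-s^2}}e^{-|y-x|^2/4s^2}
\]
is nondecreasing in $s$. Its values on the cylinders $\R^p\times\Sp^{n-p}$ satisfy $\Theta_0<\Theta_1<\dots<\Theta_{n-1}$.
\end{itemize}
Spheres count as cylinders with $p=0$. We say that $K_t$ is \emph{$\epsilon$-close to a cylinder at scale $s$ near $x$} if, after dilation by $1/s$, in the ball of radius $1/\epsilon$ about $x$ it is the region inside a normal graph over the cylinder with $C^2$ norm at most $\epsilon$.

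\begin{lemma}\label{LM:real}
For every $\epsilon>0$ there is $\epsilon'>0$ such that the following hold when $\delta\le\epsilon'^3$ and $r\le\epsilon'\sqrt\delta$.
\begin{itemize}
\item[(a)] Suppose $K_t$ is $\epsilon'$-close at scale $\sqrt\delta$ near $x$ to a cylinder that has a $p$-dimensional axis through $x$ and would vanish at time $t+\delta$. Then the flow is $\epsilon$-close to this shrinking cylinder, in any prescribed $C^l$ norm, until time $t+(1-\epsilon)\delta$. It has left $\B(x,\sqrt\delta/\epsilon)$ by time $t+(1+\epsilon)\delta$. Every $y\in\cS_r$ in this ball is within $\epsilon\sqrt\delta$ of the axis, and
\[
|u(y)-t-\delta|\le\epsilon\delta,\qquad|\Theta(y,\sqrt\delta/2)-\Theta_p|\le\epsilon.
\]
\item[(b)] Suppose $x\in\cS_r$ and $\Theta(x,\sqrt\delta/\epsilon')-\Theta(x,\sqrt\delta)\le\epsilon'$. Then, for some $p\le k$, we have $|\Theta(x,\sqrt\delta)-\Theta_p|\le\epsilon$, and $K_{u(x)-\delta}$ is $\epsilon$-close at scale $\sqrt\delta$ near $x$ to a cylinder that has a $p$-dimensional axis through $x$ and vanishes at time $u(x)$.
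\end{itemize}
\end{lemma}
\begin{proof}
Dilate a sequence of counterexamples and apply (F2). In (a) one slice of the limit is a cylinder, so the limit is the shrinking cylinder from then on. It sweeps out every point off the axis, smoothly and at a finite time. Hence points of $\cS_r$ can converge only to the axis. In (b) the limit is singular at the origin, and it is self-similar for $t\le-1$ by the monotonicity formula. So it is a shrinking cylinder centered at the origin.
\end{proof}

Let $S\subset\R^{n+1}$, $x\in S$ and $\mathsf A>1$. We call an interval of positive numbers \emph{short} if the ratio of its endpoints is at most $\mathsf A$. We call it \emph{flat for $x$} if there is a $(k-1)$-dimensional linear subspace $V$, with orthogonal projection $\pi_V$, such that
\begin{align}\label{eq:flat}
|\pi_V(y-x)|\ge|y-x|/\mathsf A\quad\text{for all $y\in S$ with $|y-x|$ in the interval.}
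\end{align}
For $k=1$ this means that there is no such $y$. We say that $S$ is \emph{$\mathsf A$-controlled down to $\rho$} if, for every $x\in S$, the interval $[\rho,\operatorname{diam}S]$ is covered by at most $\mathsf A$ intervals, each of which is short or flat for $x$.

\begin{lemma}\label{LM:pack}
A set of diameter at most $1$ that is $\mathsf A$-controlled down to $\rho\le1$ can be covered by $C(n,\mathsf A)\rho^{1-k}$ balls of radius $\rho$.
\end{lemma}
This is proved in Appendix \ref{app:pack}. The main part of the work is the next result.

\begin{proposition}\label{prop:local}
Let $x_\infty$ be a singular point of $K^\infty$, and $t_\infty:=u^\infty(x_\infty)$. One of the following two possibilities holds.
\begin{itemize}
\item[(1)] Near $x_\infty$ the singular set of $K^\infty$ coincides with $K^\infty_{t_\infty}$, and is a real analytic $k$-manifold on which $u^\infty=t_\infty$.
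\item[(2)] There are a ball $W$ about $x_\infty$ and constants $\mathsf A,\mathsf Q,\rho_0$ such that, for all large $\nu$ and all $\rho\le\rho_0$, the set $\cS_{\rho^{\mathsf Q}}\cap W$ of the flow $K^\nu$ is $\mathsf A$-controlled down to $\rho$.
\end{itemize}
\end{proposition}

\section{Proof of Theorems \ref{THM:main} and \ref{THM:sec} by assuming Proposition \ref{prop:local}}\label{sec:global}
\subsection{Proof of Theorem \ref{THM:sec}}
Take the constant sequence. The points satisfying (1) form an open subset of $\cS$. Near a point satisfying (2) we have $\mathcal{H}^{k-1}(\cS)<\infty$ by Lemma \ref{LM:pack}, so no nearby point satisfies (1). The points satisfying (1) therefore form a compact manifold. Its complement in $\cS$ is compact, and is covered by finitely many of the balls $W$. Now apply Lemma \ref{LM:pack}. \qed

\subsection{Proof of Theorem \ref{THM:main}}
\begin{lemma}\label{LM:top}
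If $H_k(K^\infty;\mathbb{Z}_2)=0$, then possibility (1) does not occur.
\end{lemma}
\begin{proof}
Write $K=K^\infty$. If (1) occurs, the preceding argument gives a closed $k$-manifold $\Sigma$, a time $t$, and a neighborhood $U$ of $\Sigma$ with $K_t\cap U=\Sigma$. By hypothesis $\Sigma$ bounds mod $2$ in $K$. By the compactness theorem for flat chains \cite{Fl}, there is a chain $Z$ mod $2$ of least mass in $K$ with $\partial Z=\Sigma$. Let $s$ be the minimum of $u$ on its support, attained at $x$. Suppose $s<t$, so that $x\notin\Sigma$.

If $x$ is regular, then $Z$ lies in $K_s$ and touches $M_s$ at $x$. This contradicts the maximum principle \cite{W4}: the support of a $(k+1)$-varifold that minimizes area to first order in a domain contains no boundary point at which $\lambda_1+\dots+\lambda_{k+1}>0$.

If $x$ is singular, then $Z$ is stationary near $x$. By (F2), a sequence of dilations of $K_s$ about $x$ converges into a plane of dimension at most $k$. This plane would contain a nonzero $(k+1)$-dimensional tangent cone of $Z$, which is impossible.

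So $Z$ lies in $K_t$. Then it has no mass in $U$, contrary to $\partial Z=\Sigma$.
\end{proof}

We claim that there are $C$ and $\mathsf Q$, depending only on $n$ and $D_0$, such that
\begin{align}\label{eq:claim}
\cS_{\rho^{\mathsf Q}}\ \text{can be covered by $C\rho^{1-k}$ balls of radius $\rho$, for all }\rho\in(0,1].
\end{align}
Otherwise there are $K^\nu$ and $\rho_\nu$ for which this fails with $C=\mathsf Q=\nu$. Necessarily $\rho_\nu\to0$. Pass to a limit as in Section \ref{sec:reform}. Since $K^\infty$ is diffeomorphic to $K^\nu$ for large $\nu$, Lemma \ref{LM:top} shows that its singular set is covered by finitely many balls $W$ as in (2). By (F1) these balls contain the set $\cS_{(\rho_\nu)^\nu}$ of $K^\nu$ when $\nu$ is large. Lemma \ref{LM:pack} gives a contradiction. This proves \eqref{eq:claim}, and with it Part (A).

For Part (B), put $\rho=r^{1/\mathsf Q}$ and refine the cover \eqref{eq:claim} as in \cite{CHN}. By compactness, the constants in (F1) and Lemma \ref{LM:real} are uniform over our class of domains. Fix a small $\theta>0$. For $x\in\cS_r$, call an index $i$ with $r\le\theta^i\le\rho$ \emph{bad} if $\cS_r\cap\B(x,2\theta^i)$ is not within $\theta^{i+1}$ of any $k$-plane. By (F3) and Lemma \ref{LM:real}, each $x$ has at most $C(\theta)$ bad indices.

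Sort the points by their sets of bad indices. There are at most $(2+|\ln r|)^{C(\theta)}$ classes. We cover each class by balls centered in it. Passing from radius $\theta^i$ to $\theta^{i+1}$ multiplies the number of balls by at most $C(n)\theta^{-n-1}$ if $i$ is bad, and by at most $C(n)\theta^{-k}$ otherwise. For $\theta$ small the total is
\[
\lesssim\rho^{1-k}(\rho/r)^k\,r^{-1/(2\mathsf Q)}=r^{1/(2\mathsf Q)-k}.
\]
This is (B) with $\gamma=1/(4\mathsf Q)$.

By (B) and (F1), $M_t\cap\cS_r$ has area $\lesssim r^{n-k+2\gamma}$, and $\cS_r$ has volume $\lesssim r^{n+1-k+2\gamma}$. On the regular part $dx=H\,d\mathcal{H}^n\,dt$ and $|A|\lesssim H$. Summing over dyadic $r$ gives (C). \qed

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}
In this section $r=\rho^{\mathsf Q}$ and $S=\cS_r\cap W$. The exponent $\mathsf Q\ge3$ and the ball $W$ will be chosen below. The number $\rho_0$ is chosen last.

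\subsection{The normal form, and axes of dimension less than $k$}
We need a normal form that is valid on a finite range of scales. Here $o(1)$ denotes quantities that tend to zero with $\epsilon$.

\begin{proposition}\label{prop:normal}
Let $\beta:=1/(10n)$ and $1\le p\le k$. Let $\epsilon$ be small, and let $r$ be small depending on $\epsilon$. Suppose that $x\in\cS_r$, that $\sqrt r\le s_1\le s_0\le\epsilon^2$, and that
\[
|\Theta(x,s)-\Theta_p|\le\epsilon\quad\text{for }s_1\le s\le s_0/\epsilon.
\]
For the integers $i\ge0$ with $s_0e^{-i/2}\ge s_1$ there are then cylinders $\cC_i$ of radius $\varrho=\sqrt{2(n-p)}$ and symmetric $p\times p$ matrices $B_i$, with operator norms $b_i$, having the following properties. The axes pass through $0$, and they carry orthonormal coordinates $y$ that differ from one another by rotations of size $o(1)$. Moreover
\begin{align}\label{eq:ode}
\sum_ib_i^2=o(1),\qquad B_{i+1}=B_i-B_i^2+O(b_i^3+e^{-\beta i}).
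\end{align}
For $e^{-i-1}\le\delta/s_0^2\le e^{-i}$, the hypersurface $\delta^{-1/2}(M_{u(x)-\delta}-x)$ is, on any fixed ball, the graph over $\cC_i$ of a function
\begin{align}\label{eq:normal}
\tfrac{\varrho}{4}\,(y\cdot B_iy-2\tr B_i)+O(b_i^2)+o(1)e^{-\beta i}\quad\text{in }C^{10}.
\end{align}
\end{proposition}
This will be proved in Section \ref{sec:normal}.

Fix a small $\epsilon$, and then $\epsilon_*\ll\epsilon$. For $x\in S$ and $0\le p\le k$, the set
\[
I_p(x):=\{s\in[\rho,\operatorname{diam}W]\mid|\Theta(x,s)-\Theta_p|\le\epsilon_*\}
\]
is an interval. The complement of these intervals consists of at most $k+2$ intervals, and they are short. Indeed, a long one would contain a long subinterval on which the density hardly drops, contrary to Lemma \ref{LM:real}(b).

Let $p<k$, and remove a short interval from the top of $I_p(x)$. The rest is flat for $x$. For $p\ge1$ this follows from Proposition \ref{prop:normal} and Lemma \ref{LM:real}(a), with $V$ containing the axis of $\cC_0$. For $p=0$, Lemma \ref{LM:real} shows that $S$ has no points at these distances from $x$.

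If the density of $x_\infty$ is less than $\Theta_k$, then $I_k(x)$ is empty for small $W$ and large $\nu$, and (2) holds. So from now on $x_\infty$ has density $\Theta_k$, and only $I_k(x)$ remains to be treated.

\subsection{The vanishing time of a cross-section}
Put $m=n-k$ and $\R^{n+1}=\R^k\times\R^{m+1}$, and write $z_x$ for the first component of $x$. Translate $(x_\infty,t_\infty)$ to the origin. After a rotation and a large dilation, the flows with large $\nu$ are as close as we please to the standard shrinking $\R^k\times\Sp^m$, on a large compact subset of $\{t<0\}$. For $W$ small we also have $\Theta(x,1/\epsilon_*)\le\Theta_k+\epsilon_*$ on $W$. In the new units we use Proposition \ref{prop:normal} with $s_0=1$.

When the cross-section of $K_t$ over $z\in\R^k$ is strictly convex, let $h(z,\omega,t)$, $\omega\in\Sp^m$, be its support function. In Appendix \ref{app:eq} we derive the equation
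\begin{align}\label{eq:h}
h_t=\Big(\delta_{ab}-\frac{h_ah_b}{1+h_ch_c}\Big)\big(h_{ab}-\mathcal{R}^{ij}\nabla_ih_a\nabla_jh_b\big)-\tr\mathcal{R}^{-1}.
\end{align}
Here $a,b,c$ denote $z$-derivatives, $\nabla$ is the connection of $\Sp^m$, and $\mathcal{R}^{ij}$ is the inverse of $\mathcal{R}=\nabla^2h+h\,\mathrm{Id}$. The shrinking cylinder about the line or plane $z\mapsto\Gamma+P(z-z_0)$ is the solution
\begin{align}\label{eq:cyl}
\big(\Gamma+P(z-z_0)\big)\cdot\omega+\sqrt{2m(T-t)}\;w_P(\omega),\qquad w_P:=\sqrt{1+P^{\top}\omega\cdot P^{\top}\omega}.
\end{align}
By analytic continuation this still solves \eqref{eq:h} for complex $\Gamma$, small complex $P$, and complex $T$ with $\Re T>t$.

At a fixed time $t$ we decompose a function $h$ in the same way:
\begin{align}\label{eq:decomp}
h=\Gamma(z)\cdot\omega+\sqrt{2m(T(z)-t)}\;\big(w_{P(z)}+\psi(z,\omega)\big),\qquad P:=\partial_z\Gamma,
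\end{align}
where $\psi$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. Since $w_P$ is even, $\Gamma$ is determined by the first harmonics of $h$, and then the square root is determined by the average of $h$.

\begin{lemma}\label{LM:T}
Let $x\in S$ and $\Theta(x,\sqrt\delta)\ge\Theta_k-\epsilon$, where $r\ll\delta$ and $e^{-i-1}\le\delta\le e^{-i}$. At time $u(x)-\delta$, the cross-sections near $x$ satisfy, in $C^2(|y|\le2)$,
\begin{align}\label{eq:TB}
\delta^{-1}\big(T(z_x+\sqrt\delta\,y)-u(x)\big)=\tfrac12\,y\cdot B_iy-\tr B_i+o(1)b_i+O(\delta^\beta).
\end{align}
In particular, at $z_x$,
\begin{align}\label{eq:star}
|T-u(x)|\lesssim\delta\big(|\nabla^2T|+\delta^\beta\big),\qquad|\nabla T|\le\sqrt\delta\,\big(o(1)|\nabla^2T|+C\delta^\beta\big).
\end{align}
\end{lemma}
\begin{proof}
The left side of \eqref{eq:TB} depends smoothly on $\cC_i$ and on the graph function $v$ in \eqref{eq:normal}, and it vanishes when $v=0$. At the standard cylinder its linearization sends $v(y)$ to $2v/\varrho$. Finally, $\cC_i$ is $o(1)$-close to the standard cylinder.
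\end{proof}

The next definitions involve constants $\Lambda,G\ge4$, $\eta\le1/(10\Lambda)$ and $\kappa\le\beta/50$. They depend only on $n$, and are fixed in Section \ref{sec:step}. Let $s$ be a reference time, and $t=s-\delta$. A holomorphic function $h:U\to C^{2,1/2}(\Sp^m)$, $U\subset\C^k$, is \emph{admissible} if it has the form \eqref{eq:decomp}, with the principal square root, and
\begin{align}\label{eq:adm}
|T-s|\le\delta/2,\qquad|P|\le\eta-\delta^{\kappa/2},\qquad\|\psi\|\le\delta^\kappa.
\end{align}
It is \emph{good} if in addition $|T-s|\le2\eta\delta$. For real $z_0$ put
\[
\Omega_L(z_0):=\{z\in\C^k\mid|\Re z-z_0|+G|\Im z|<L\}.
\]
This set lies between the complex balls of radii $L/2G$ and $L$.

We call the \emph{flow} admissible, or good, on $\Omega_L(z_0)$ at time $t$ if there is such a function $h$ on $\Omega_L(z_0)$ that is, for real $z$, the support function of the convex set $K_t\cap(\{z\}\times\B(0,1))$. By Cauchy's estimates, an admissible flow is close to a cylinder at scale $\sqrt\delta$ over every real point whose distance from the boundary is much larger than $\sqrt\delta$. So Lemma \ref{LM:real}(a) applies there.

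\begin{proposition}\label{prop:step}
Let $\delta$ be small, $\delta':=\delta/\Lambda$ and $\mu:=\delta^{1/2-3\kappa}$. Primes refer to the time $s-\delta'$.
\begin{itemize}
\item[(A)] Suppose the flow is good on $\Omega_L(z_0)$ at time $s-\delta$. Then over $\B(z_0,L-\mu)$ it is smooth until time $s-\delta'$, with $H\lesssim\delta^{-1/2}$. At that time it is admissible on $\Omega_{L-\mu}(z_0)$, and
\begin{align}\label{eq:step}
|T'-T|\lesssim\delta^{1+\kappa},\qquad|\Gamma'-\Gamma|\lesssim\sqrt\delta.
\end{align}
The bounds for $P'$ and $\psi'$ in \eqref{eq:adm} remain true if $\delta'$ is replaced by any number in $[\delta'/2,2\delta']$.
\item[(B)] To any function $\tilde h$ that is good on $U$ at time $s-\delta$ one can associate a function $\cE\tilde h$ that is admissible at time $s-\delta'$ on $\{z\mid\overline{\B}(z,\mu/2G)\subset U\}$, and satisfies \eqref{eq:step}. If the flow $h$ and $\tilde h$ are both good on $\Omega_L(z_0)$, with $\|h-\tilde h\|\le\delta$ there, then on $\Omega_{L-\mu}(z_0)$
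\begin{align}\label{eq:compare}
\|h'-\cE\tilde h\|\lesssim\sup\|h-\tilde h\|+\exp(-\delta^{-\kappa/3}).
\end{align}
\item[(C)] Fix $\delta$ and $s=0$. A flow that is sufficiently close to the standard cylinder, on a sufficiently large compact subset of $\{t<0\}$, is good on $\Omega_1(0)$ at time $-\delta$, with $T$, $P$ and $\psi$ as small as we please.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:dich}
Let $\sigma,\bar\delta>0$. For a suitable choice of the dilation above, either possibility (1) of Proposition \ref{prop:local} holds, or there are $\delta\le\bar\delta$ and $L\in[\delta^\kappa,1]$ with the following properties. At time $-\delta$ the flows $K^\nu$ with $\nu$ large are admissible on $\Omega_L(0)$, for all reference times near $0$. The functions $T^\nu$ converge to $T^\infty$ locally uniformly, and
\begin{align}\label{eq:nonflat}
\sup_{\B(0,L/8G)}|T^\infty|\ge\delta^{1+\sigma}.
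\end{align}
\end{proposition}
These two propositions will be proved in Sections \ref{sec:step} and \ref{sec:dich} respectively.

Take $\sigma\ll\kappa$, and then $\bar\delta$ small. We assume \eqref{eq:nonflat} and prove (2). Put
\[
D:=\lceil\sigma|\ln\delta|\rceil+3,\qquad\mathsf Q:=5D.
\]
Every factor $C(n)^D$ below is $\delta^{-O(\sigma)}$, hence at most $\delta^{-\kappa/8}$. We will only consider times at least $\rho^{4D}$ before the arrival time of the point in question. For small $\rho$ this is much larger than $r$, in the old units as well as in the new ones.

On $\B(0,L/8G)$, the Taylor terms of $T^\infty$ of degree at least $D$ add up to at most $4^{-D}\delta$. By \eqref{eq:star} and Cauchy's estimates, $|T^\infty(0)|\lesssim\delta^{1+\beta}$. So by \eqref{eq:nonflat} some homogeneous term $T_d$ satisfies
\begin{align}\label{eq:coeff}
|T_d|\,(L/8G)^d\ge\delta^{1+2\sigma},\qquad1\le d<D.
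\end{align}
Choose $W$ small and $\nu$ large. Then $W\subset K_{-\delta}$. For every $x\in S$, the flow is admissible on $\Omega_{L/2}(z_x)$ at time $-\delta$ with reference time $u(x)$, and \eqref{eq:coeff} holds at $z_x$ up to a factor $2$.

\subsection{The decreasing degree}
Let $y\in S$, $s=u(y)$ and $N\in\{2,D\}$. Suppose the flow is admissible on $\Omega_{L_0}(z_y)$ at time $s-\delta_0$, where $\delta_0$ is small and $\frac18\delta_0^{1/2-4\kappa}\le L_0\le1$. If $N=D$, we assume that $\delta_0$ is within a factor $2$ of the $\delta$ above.

Put $\delta_j=\delta_0\Lambda^{-j}$ and $\epsilon_j=\delta_j^{\kappa/2}$. Let $T_j$ be the function $T-s$ at time $s-\delta_j$, and let $T_{j,d}$ be its Taylor term of degree $d$ at $z_y$. For radii $\ell_j$, with $\ell_0:=\eta L_0/8G$, define $\lambda_j=\ell_{j+1}/\ell_j$ and
\[
Q_{j,d}:=\frac{\ell_j^d\,T_{j,d}}{\eta\delta_j}\quad(1\le d<N),\qquad Q_{j,N}:=\Big(\frac{\ell_j}{\ell_0}\Big)^N\frac{\delta_0}{\delta_j}.
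\]
The number $Q_{j,N}$ stands in for all the terms of degree at least $N$.

\begin{lemma}\label{LM:degree}
There are radii $\ell_0>\ell_1>\cdots$ and integers $N=d_0\ge d_1\ge\cdots\ge1$ with the following properties. They are defined up to the first index $J$ with $\ell_J<\delta_J^{1/2-4\kappa}$, or until $\delta_j$ reaches $\rho^{4D}$. The flow is good on $\Omega_{\ell_j/2}(z_y)$ at time $s-\delta_j$, and
\begin{gather}
|Q_{j,d}|\le|Q_{j,d_j}|=1,\qquad Q_{j+1,d}=\Lambda\lambda_j^d\big(Q_{j,d}+O(\epsilon_j)\big),\label{eq:Q}\\
\Lambda\lambda_j^{d_j}\le1+O(\epsilon_j),\qquad\Lambda\lambda_j^{d_{j+1}}\ge1-O(\epsilon_j).\label{eq:lambda}
\end{gather}
On $\Omega_{\ell_j/2}(z_y)$, the remainder of $T_j$ after its terms of degree less than $N$ is at most
\begin{align}\label{eq:rem}
\big(\tfrac{\eta}{8}Q_{j,N}+C\epsilon_0\big)\delta_j.
\end{align}
\end{lemma}
\begin{proof}
For $j=0$, Cauchy's estimates give $|Q_{0,d}|\le1$ and \eqref{eq:rem}. Suppose the flow is admissible at step $j$ and satisfies these two bounds. By Lemma \ref{LM:real}(a), $|T_j(z_y)|\le\eta\delta_j/4$. On $\Omega_{\ell_j/2}$ the terms of degrees $1,\dots,N-1$ add up to at most $\eta\delta_j\sum2^{-d}\le\eta\delta_j$. So the flow is good there.

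If $j<J$, apply Proposition \ref{prop:step}(A). The difference $F_j=T_{j+1}-T_j$ is holomorphic and $O(\delta_j^{1+\kappa})$ on $\Omega_{\ell_j/2-\mu_j}$, where $\mu_j=\delta_j^{1/2-3\kappa}$. This set contains $\B(z_y,\ell_j/8G)$. Cauchy's estimates then give the recursion in \eqref{eq:Q}, whatever the value of $\ell_{j+1}$.

Choose $\ell_{j+1}$ so that $\max_{d\le d_j}|Q_{j+1,d}|=1$, and let $d_{j+1}$ attain this maximum. Then \eqref{eq:lambda} follows, and so
\begin{align}\label{eq:ratio}
\frac1{2\Lambda}\le\lambda_j\le\Lambda^{-1/2N},\qquad\Big(\frac{\ell_{j+1}}{\ell_i}\Big)^N\le\frac{2\delta_{j+1}}{\delta_i}\quad(i\le j).
\end{align}
In particular $\ell_{j+1}/2\le\ell_j/2-\mu_j$. For $d>d_j$ we obtain
\begin{align}\label{eq:high}
|Q_{j+1,d}|\le\Lambda^{-1/3N}|Q_{j,d}|+C\epsilon_j\le1.
\end{align}

Finally, the remainder of $F_i$ on $\Omega_{\ell_{j+1}/2}$ is at most $C^N\delta_i^{1+\kappa}(\ell_{j+1}/\ell_i)^N$. If $\ell_{j+1}\le\ell_i/8G$, this follows by summing the Taylor series. Otherwise we estimate $F_i$ and its Taylor polynomial separately. By \eqref{eq:ratio} this bound is $\lesssim\epsilon_i\delta_{j+1}$. We sum over $i$ and add the remainder of $T_0$, which is at most $\frac\eta8\delta_0(\ell_{j+1}/\ell_0)^N$. This gives \eqref{eq:rem}.
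\end{proof}

By Lemma \ref{LM:real}(a), we have $\Theta(y,\sqrt{\delta_j})\ge\Theta_k-\epsilon$ at each of these steps, so Lemma \ref{LM:T} applies. We first use this to show that points of $S$ are approximate critical points of $T$.

\begin{lemma}\label{LM:crit}
In the situation above, if $\delta_0^3\ge\rho^{4D}$, then $L_0|\nabla T_0(z_y)|\le\delta_0^{1+\kappa/4}$.
\end{lemma}
\begin{proof}
Suppose not, and take $N=2$. Then $|Q_{0,1}|\gtrsim\delta_0^{\kappa/4}$, while $\sum\epsilon_j\lesssim\delta_0^{\kappa/2}$. By \eqref{eq:Q} and \eqref{eq:lambda}, for all $j$,
\[
|Q_{j,1}|\gtrsim\delta_0^{\kappa/4},\qquad|\nabla T_j(z_y)|\ge\tfrac12|\nabla T_0(z_y)|.
\]
Since $|Q_{j,1}|\le1$, we get $\ell_j\lesssim\delta_j\delta_0^{-1-\kappa/4}$. So the index $J$ is reached, with $\delta_J\ge\delta_0^3$. There $\ell_J$ is comparable to $\delta_J^{1/2-4\kappa}$, and hence
\[
|\nabla T_J(z_y)|\gtrsim\delta_J^{1/2+5\kappa},\qquad|\nabla^2T_J(z_y)|\lesssim\delta_J^{8\kappa}.
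\]
This contradicts \eqref{eq:star}.
\end{proof}

\subsection{Analysis at distances larger than $\ell_J$}
Fix $x\in S$, and apply Lemma \ref{LM:degree} to $x$ with $N=D$ and $L_0=L/2$, starting at time $-\delta$. We only use indices with $\ell_j\ge\rho$. For these, \eqref{eq:ratio} gives $\delta_j\ge\delta_0\rho^D/2$, so Lemma \ref{LM:crit} is available.

The indices split into at most $D$ runs $j_1\le j\le j_2$ on which $d_j$ has a constant value $d$. On a run, $\Lambda\lambda_j^d=1+O(\epsilon_j)$ for $j<j_2$. We iterate \eqref{eq:Q} forward for the degrees $d'\ge d$, and backward for $d'<d$. This gives
\begin{align}\label{eq:run}
\begin{split}
Q_{j,d}&=Q_{j_1,d}+O(\epsilon_0),\\
|Q_{j,d'}|&\le\Lambda^{-(j-j_1)/3D}+C\epsilon_0\quad(d'>d),\\
|Q_{j,d'}|&\le\Lambda^{-(j_2-j)/3D}+C\epsilon_0\quad(d'<d).
\end{split}
\end{align}
Choose an integer $A_1$ with $\Lambda^{-A_1/3D}\le\epsilon_0$. By \eqref{eq:coeff}, some $d'<D$ has $|Q_{0,d'}|\ge\delta^{O(\sigma)}\gg\epsilon_0$. So the run with $d=D$ has length at most $A_1$.

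Consider a run with $d<D$, and an index $j$ at distance at least $A_1$ from both of its ends. Put $Q=Q_{j_1,d}$. By \eqref{eq:run}, \eqref{eq:rem} and Cauchy's estimates,
\begin{align}\label{eq:grad}
\frac{\ell_j}{\eta\delta_j}\nabla T_j(z_x+\ell_j\zeta)=\nabla Q(\zeta)+O(\epsilon_0)\quad\text{for }|\zeta|\le\frac1{16G}.
\end{align}
The polynomial $Q$ is real and has norm one, so $|Q(e)|\ge C^{-D}$ for some real unit vector $e$. By Euler's identity, $|\nabla Q(e)|\ge C^{-D}$. After enlarging $C$, it follows that
\begin{align}\label{eq:cone}
|\nabla Q(\zeta)|\ge C^{-D}|\zeta|^{d-1}\quad\text{for real $\zeta$ within angle $C^{-D}$ of $\pm e$}.
\end{align}

Now let $y\in S$ with $1/(32\Lambda G)\le|y-x|/\ell_j\le1/(16G)$. Over $z_y$ the flow has been smooth, with $H\ll1/r$, from time $-\delta$ until time $u(x)-\delta_j$. So $y$ still belongs to $K_{u(x)-\delta_j}$. Since $|P|\le\eta$ and $\sqrt{\delta_j}\ll\ell_j$, we get $|y-x|\le2|z_y-z_x|$.

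By Lemma \ref{LM:real}(a), $|u(y)-u(x)|\le3\eta\delta_j$. Hence the same slice is admissible on $\Omega_{\ell_j/4}(z_y)$ with reference time $u(y)$. Lemma \ref{LM:crit} and \eqref{eq:grad} give $|\nabla Q(\zeta)|\lesssim\delta^{\kappa/4}$ at $\zeta=(z_y-z_x)/\ell_j$. Therefore $\zeta$ lies outside the cone in \eqref{eq:cone}, and \eqref{eq:flat} holds with $V=e^\perp\cap\R^k$.

By \eqref{eq:ratio} these ranges of $|y-x|$ overlap for consecutive $j$, and $e$ depends only on the run. So the distances above $\max\{\rho,\ell_J\}$ are covered by at most $D$ flat intervals and a bounded number of short ones. The constants depend on $D$ and $\delta$, but not on $x$, $\nu$ or $\rho$. If the radii reach $\rho$ no later than at the index $J$, we are done.

\subsection{Analysis at distances smaller than $\ell_J$}
We have $d_J\le2$. Otherwise \eqref{eq:lambda} would give $\lambda_{J-1}\ge\Lambda^{-1/2+4\kappa}$, and the process would not stop at $J$. Since $|Q_{J,d_J}|=1$, \eqref{eq:TB} shows that $b_i\gtrsim\delta_J^{8\kappa}$ for the index $i$ corresponding to $\delta_J$.

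Choose $i_*$ with $e^{-i_*/2}$ comparable to $\ell_J$, so that $e^{-i_*}$ is comparable to $\delta_J^{1-8\kappa}$. By \eqref{eq:ode}, $b_{i+1}=(1+o(1))b_i+O(e^{-\beta i})$. Hence $\delta_J^{9\kappa}\lesssim b_{i_*}+e^{-\beta i_*}$. As $\kappa\le\beta/50$, we obtain $b_i\ge e^{-\beta i/4}$, first for $i=i_*$ and then inductively for larger $i$. Thus, as long as $i\ge i_*$ and $e^{-i/2}$ is not below $I_k(x)$,
\begin{align}\label{eq:ode2}
B_{i+1}=B_i-B_i^2+O(b_i^3),\qquad\sum b_i^2=o(1),\qquad e^{-\beta i}\le b_i^4.
\end{align}

\begin{lemma}\label{LM:matrix}
This finite range of indices splits into two intervals, on each of which there is a fixed unit vector $e$ with $|B_ie|\ge b_i/2$.
\end{lemma}
\begin{proof}
Let $p_i$ be the largest eigenvalue of $B_i$, and $-q_i$ the smallest. Then
\[
p_{i+1}=p_i-p_i^2+O(b_i^3),\qquad q_{i+1}=q_i+q_i^2+O(b_i^3).
\]
Once $q_i\ge p_i$, this persists. So $b_i=p_i$ on a first interval, and $b_i=q_i$ on a second one.

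On the first interval, $w_i=q_i/p_i\in[-1,1]$ satisfies $w_{i+1}=w_i+b_iw_i(1+w_i)+O(b_i^2)$. Taking positive parts gives $w_{i+1}^+\ge w_i^++q_i^+-Cb_i^2$, and hence $\sum q_i^+\le2$. Let $e$ be a top eigenvector at the first index, and put $v_i=(B_i-p_i)e$. Then $v_{i+1}=(1-p_i-B_i)v_i+O(b_i^3)$, so
\[
\frac{|v_{i+1}|}{p_{i+1}}\le(1+2q_i^+)\frac{|v_i|}{p_i}+Cb_i^2.
\]
Therefore $|v_i|=o(1)p_i$. The second interval is reduced to this case by reversing the order of the indices and replacing $B_i$ by $-B_i$.
\end{proof}

Take $i$ in one of the two intervals, and $y\in S$ with $\frac12\le e^{i/2}|y-x|\le1$. Since $\epsilon_*\ll\epsilon$, Lemma \ref{LM:real} shows that $|y-x|\le2|z_y-z_x|$, and that Lemma \ref{LM:T} applies to $y$ at the time $u(x)-e^{-i}$. Put $\zeta=e^{i/2}(z_y-z_x)$. By \eqref{eq:TB} at $x$,
\[
e^{i/2}\nabla T(z_y)=B_i\zeta+o(1)b_i,\qquad|\nabla^2T(z_y)|\lesssim b_i.
\]
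Then \eqref{eq:star} at $y$ gives $|B_i\zeta|=o(1)b_i$. So $\zeta$ makes an angle of at least $1/10$ with $\pm e$, and \eqref{eq:flat} holds with $V=e^\perp\cap\R^k$.

Up to short intervals, the rest of $I_k(x)$ is therefore covered by two flat intervals. This completes the proof of Proposition \ref{prop:local}. \qed

\section{Proof of Proposition \ref{prop:dich}}\label{sec:dich}
The difficulty is that the flow preserves holomorphy on the domains $\Omega_L$, whereas the three circles theorem needs balls. We apply that theorem to the iterates of $\cE$, which can be formed on any domain, and then return to the flow by \eqref{eq:compare}.

We work with $K^\infty$ and the reference time $0$. Put $\delta_j=\Lambda^{-j}$ and $\mu_j=\delta_j^{1/2-3\kappa}$, and fix $j_0$ large depending on $\sigma$ and $\bar\delta$. By Proposition \ref{prop:step}(C) we can choose the dilation so that the flow is good on $\Omega_1=\Omega_1(0)$ at time $-\delta_{j_0}$.

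Let $L_{j_0}=1$ and $L_{j+1}=L_j-2j^{-2}$, so that $L_j\ge\frac12$. Suppose the flow is admissible on $\Omega_{L_j}$ at time $-\delta_j$, and
\begin{align}\label{eq:continue}
|T|\le\eta\delta_j\quad\text{on }\Omega_{L_j-j^{-2}}.
\end{align}
Then it is admissible on $\Omega_{L_{j+1}}$ at time $-\delta_{j+1}$.

If \eqref{eq:continue} holds for all $j$, the functions $\Gamma$ converge uniformly on $\Omega_{1/2}$ by \eqref{eq:step}. Over $\B(0,\frac12)$ the flow is smooth for $t<0$, and the nested cross-sections shrink to the real analytic graph of the limit. By Lemma \ref{LM:real}(a) nothing remains there after time $0$. This is possibility (1).

Otherwise let $j$ be the first index at which \eqref{eq:continue} fails, say at the point $z_*$. Let $\tilde h_j$ be the slice at time $-\delta_j$, defined on $U_j=\Omega_{L_j}$. For $i\ge j$ put
\[
\tilde h_{i+1}=\cE\tilde h_i,\qquad U_{i+1}=\big\{z\mid\overline{\B}(z,2\mu_i)\subset U_i\cap\{|\tilde T_i|<\eta\delta_i\}\big\}.
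\]
Then $z_*\notin U_{j+1}$. By \eqref{eq:step}, $|\tilde T_i|\le\Lambda\eta\delta_i(1+C\delta_i^\kappa)$ on $U_i$ for all $i\ge j$.

\subsection{A monotone quantity}
Given a ball $\B(w,R_j)\subset U_j$, let $R_i'\le R_i$ be the largest radius such that $|\tilde T_i|<\eta\delta_i$ on $\B(w,R_i')$, and put
\[
R_{i+1}=R_i'-2\mu_i,\qquad\theta_i=\ln(R_i/R_i').
\]
Then $\B(w,R_i)\subset U_i$. The logarithm of $\mathcal{M}_i(R):=\sup_{\B(w,R)}|\tilde T_i|$ is convex in $\ln R$. If $\theta_i>0$, then $\mathcal{M}_i(R_i')\ge\eta\delta_i$, and convexity gives
\begin{align}\label{eq:three}
\mathcal{M}_i(R)\ge\eta\delta_i\Big(\frac R{R_i'}\Big)^{N_i}\quad\text{for }R\le R_i',\qquad N_i:=\frac{\ln\Lambda+C\delta_i^\kappa}{\theta_i}.
\end{align}
At $R=R_i'\exp(-\theta_i(1-C'\delta_i^\kappa))$, with $C'$ large, the right side exceeds $\eta\delta_{i+1}$ by more than the error in \eqref{eq:step}. So $R_{i+1}'$ is at most this radius, and
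\[
\theta_{i+1}\ge(1-C'\delta_i^\kappa)\theta_i-C\mu_i/R_i'.
\]
As long as the radii satisfy $R_i'\ge\delta_i^{1/4}$, it follows that
\begin{align}\label{eq:mono}
\theta_{i'}\ge\tfrac12\theta_i-\delta_j^{1/10}\quad\text{for }i'\ge i\ge j.
\end{align}

We claim that, if $R_j\ge j^{-2}/2G$ and $1\le l\le\delta_j^{-1/20}$, then
\begin{align}\label{eq:chain}
\B(w,R_j/2)\not\subset U_{j+l}\quad\Longrightarrow\quad\B(w,R_j/8)\not\subset U_{j+20l}.
\end{align}
If the conclusion fails, the radii stay above $R_j/9$ until the index $j+20l$. By the hypothesis, $\theta_i\ge1/(2l)$ for some $i<j+l$. By \eqref{eq:mono}, all later $\theta_i$ are at least $1/(5l)$. Then $R_{j+20l}\le e^{-19/5}R_j<R_j/9$, a contradiction.

\subsection{Propagation to the origin}
For $w$ on the segment from $z_*$ to $0$, put $R(w)=(L_j-|\Re w|-G|\Im w|)/2G$. Then $\B(w,R(w))\subset U_j$ and $R(w)\ge j^{-2}/2G$. Move $w$ toward $0$ in steps of length $R(w)/4$. Each step multiplies $R(w)$ by at least $1+1/(8G)$, so we arrive after $O(\ln j)$ steps. If $w'$ follows $w$, then $\B(w',R(w')/2)\supset\B(w,R(w)/8)$. Applying \eqref{eq:chain} at each step, we find
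\[
\B(0,R(0)/2)\not\subset U_{j+l}\quad\text{for some }l\le j^C.
\]

Now take $w=0$, $R_j=R(0)$ and $C_*=4\sigma^{-1}\ln(8G)$. Let $i_1\ge j$ be the first index with $\theta_{i_1}\ge C_*/i_1$. Up to this index $R_i\gtrsim i^{-C_*}$, so \eqref{eq:mono} applies. As before, it gives $\theta_i\ge1/(5l)$ for $j+l\le i\le i_1$. Hence $i_1$ exists, and $i_1\le j+l+5C_*l+1$.

Put $\delta=\delta_{i_1}$ and $L=R_{i_1}$. Then $L\ge\delta^\kappa$ and $N_{i_1}\le2|\ln\delta|/C_*$. So \eqref{eq:three} gives
\begin{align}\label{eq:lower}
\mathcal{M}_{i_1}(L/8G)\ge\eta\delta(8G)^{-N_{i_1}}\ge\eta\delta^{1+\sigma/2}.
\end{align}
If $R_{i_1}'\le L/8G$, this inequality is immediate.

We return to the flow. By induction on $i\in[j,i_1]$, it is admissible on $\Omega_{R_i}$ at time $-\delta_i$, and there
\[
\|h-\tilde h_i\|\le C^{i-j}\exp(-\delta_j^{-\kappa/3})\le\delta^{10}.
\]
The last inequality holds because $i_1$ is bounded by a power of $j$. For the induction step, note that this estimate gives $|T|\le\frac32\eta\delta_i$ on $\Omega_{R_i'-\mu_i}$, so Parts (A) and (B) of Proposition \ref{prop:step} apply. Now \eqref{eq:lower} implies \eqref{eq:nonflat}.

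We have applied Part (A) finitely many times. Each time we had $|T|\le\frac32\eta\delta_i$ on a relatively compact subset of the domain of admissibility. For large $\nu$ the same steps apply to $K^\nu$. Indeed, at each step the extensions are uniformly bounded and converge at real points by (F1), so they converge locally uniformly by Vitali's theorem. The statement about reference times follows from the last assertion of Part (A), or from Part (C) if no step was taken. \qed

\section{Proof of Proposition \ref{prop:step}}\label{sec:step}
Rescale so that the time interval is $I=[-1,-1/\Lambda]$ and $s=0$. We keep the letter $\delta$ for its original value, and put $R=\delta^{-2\kappa}$. The margin $\mu$ becomes $\delta^{-3\kappa}$, which is much larger than $R$.

If $h$ is a cylinder \eqref{eq:cyl} plus a function $v$, then \eqref{eq:h} reads
\begin{align}\label{eq:v}
v_t=\Delta_zv+\frac{(\Delta_{\Sp^m}+m)v}{2m|t|}+\mathcal{N}(v).
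\end{align}
The term $\mathcal{N}$ does not depend on $\Gamma$ or $z$, because $\mathcal{R}$ annihilates first harmonics. It is holomorphic in $P$, $T$ and the $2$-jet of $v$, and it vanishes at $v=0$. Its derivative with respect to the jet is $O(|P|+|T|+\|v\|)$.

We write $\|v\|_a$ for the parabolic $C^{2,1/2}$ norm on $\B(0,a)\times\Sp^m\times I$, the ball being real. Solutions are complex valued. Constants may depend on $\Lambda$, except those called $C_0$.

\begin{lemma}\label{LM:pde}
There are $\eta_0>0$ and $a_0$ such that the following hold when $|P|$, $|T|$ and the norms of all the given data and solutions are at most $\eta_0$.
\begin{itemize}
\item[(a)] An initial value $v_0$ on $\R^k\times\Sp^m$ has a unique small solution, which is holomorphic in $(v_0,P,T)$. It differs from the solution with $\mathcal{N}=0$ by $O\big((|P|+|T|+\|v_0\|)\|v_0\|\big)$.
\item[(b)] The difference $w$ of two solutions on $\B(0,a)$, $a\ge8$, satisfies
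\[
\|w\|_{a/2}\lesssim\|w(-1)\|_{C^{2,1/2}}+e^{-a/4}\|w\|_a.
\]
\item[(c)] Suppose $\|v\|_{a_0}\le\epsilon$, and $v(-1)$ extends holomorphically to the complex ball of radius $a_0$ with bound $\epsilon$. Then $v$ extends to the complex unit ball, with bound $C\epsilon$ in $C^{2,1/2}(\Sp^m\times I)$.
\item[(d)] Let $P=T=0$. For every $a$ there is $a'$ such that, if $\|v\|_{a'}$ is small enough, then $v(-1/\Lambda)$ extends to the complex ball of radius $a$, with bound $C(a)\|v\|_{a'}$.
\end{itemize}
\end{lemma}
This is proved in Appendix \ref{app:pde}. Part (C) of the proposition follows from (d).

\subsection{Construction of $\cE$}
Let $h$ be good on the complex ball $\B(z_0,2R)$. Denote by $h^{z_0}$ the cylinder \eqref{eq:cyl} with parameters $\Gamma(z_0)$, $P(z_0)$ and $T(z_0)$. Cauchy's estimates give $|\partial_zP|+|\partial_zT|\le C_0/R$ on $\B(z_0,R)$. Hence
\begin{align}\label{eq:frozen}
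\|h-h^{z_0}(-1)\|\le C_0\delta^\kappa\quad\text{on the complex ball }\B(z_0,3R^{1/4}).
\end{align}
Restrict this difference to $z_0+\R^k$, and cut it off between the radii $R^{1/4}$ and $2R^{1/4}$. Let $v$ be the solution of \eqref{eq:v} with this initial value. We define $\cE h(z_0)$ to be the value of $h^{z_0}+v$ at $z_0$ and at time $-1/\Lambda$. By (a) this is holomorphic in $z_0$.

Let $\Pi$ be the projection onto the harmonics of degree at least two. On its range the linear evolution over $I$ has norm at most $C_0\Lambda^{-1/2-1/m}$. Therefore
\begin{align}\label{eq:E}
\begin{split}
\cE h&=\Gamma\cdot\omega+\sqrt{2m(T+1/\Lambda)}\;w_P+F,\\
\|F\|&\lesssim\delta^\kappa,\qquad\|\Pi F\|\le(C_0\Lambda^{-1/m}+C\eta)\Lambda^{-1/2}\delta^\kappa.
\end{split}
\end{align}
By Cauchy's estimates on unit balls, $\Gamma$, $P$ and $T$ change by $O(\delta^\kappa)$. In the original units this gives \eqref{eq:step}. Since $\Pi w_P=O(\eta^2)$ and $w_{P'}-w_P=O(\eta\delta^\kappa)$, we also obtain
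\[
\|\psi'\|\le(C_0\Lambda^{-1/m}+C\eta)\delta^\kappa.
\]
Choose $\Lambda$ large, and then $\eta$ small, so that this is at most $\delta^\kappa/2$. Choose $\kappa\le\beta/50$ with $(2\Lambda)^\kappa\le2$. Then $\|\psi'\|\le(\delta'/2)^\kappa$, and $|P'|\le\eta-(2\delta')^{\kappa/2}$ for small $\delta$. So $\cE h$ is admissible, with the room asserted in (A).

\subsection{Extension of the flow}
Suppose the flow is good on $\Omega_L=\Omega_L(0)$ at time $-1$. Let $a$ be a large constant, and put $G=2a$ and $L'=L-10GR$. Define
\[
\bar h(z,\omega,t):=h^z(z,\omega,t),\qquad\mathcal{D}_q:=\{|\Im z|<q/2,\ |\Re z|<L'-qa\}.
\]
We claim that, for a small constant $\eta_1$ and every integer $q\ge1$, the solution $h$ extends holomorphically to $\mathcal{D}_q$, with
\begin{align}\label{eq:ext}
\|h-\bar h\|_{C^{2,1/2}(\Sp^m\times I)}\le\eta_1.
\end{align}
Near a real point $z$, Lemma \ref{LM:real}(a) shows that the flow is smooth during $I$, and is as close to $h^z$ as we please when $\delta$ is small. So the case $q=1$ follows from (c).

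Assume the claim for $q$, and let $|\Im z|\le q/2-1/4$ and $|\Re z|<L'-(q+1)a$. On the real ball of radius $a-1$ about $z$, Cauchy's estimates give $\|h-h^z\|\le C\eta_1\le\eta_0$. By \eqref{eq:frozen}, (b) and (c), the difference extends to the complex unit ball about $z$, with bound $C(\delta^\kappa+e^{-a/4}\eta_1)$. For $a$ large and $\delta$ small this implies \eqref{eq:ext} on that ball. These balls cover $\mathcal{D}_{q+1}$. The extensions agree, because a nonempty intersection of two of the balls is convex and meets $\mathcal{D}_q$. This proves the claim.

The sets $\mathcal{D}_q$ cover $\Omega_{L'-a}$. Let $z\in\Omega_{L'-10GR}$, and let $\tilde h$ be as in (B). On the real ball of radius $R^{1/4}$ about $z$, both $h$ and the solution defining $\cE\tilde h(z)$ are within $\eta_0$ of $\tilde h^z$. Their initial values there are $h$ and $\tilde h$. So (b) gives \eqref{eq:compare}.

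Taking $\tilde h=h$, we see that $h'$ also has the form \eqref{eq:E}, and so satisfies the same estimates as $\cE h$. Since the sets $K_t$ are nested, no other part of the flow can enter the cross-sections. This proves (A). \qed

\section{Proof of Proposition \ref{prop:normal}}\label{sec:normal}
Put $m=n-p$, and let $\Sigma_\tau$ be the flow rescaled about $(x,u(x))$ at the scale $s_0e^{-\tau/2}$. We consider cylinders $\cC$ of radius $\varrho$ with $p$-dimensional axis through $0$, and write $X^\perp$ for the component of $X$ normal to the axis.

Fix an even function $\xi$, smooth and positive away from $0$, with $\xi(s)=e^{2|s|}-1$ for $|s|\le\frac14$ and $\xi$ constant for $|s|\ge\frac12$. Define
\[
\mathbf d_{\cC}(\tau)^2:=\int_{\Sigma_\tau}\xi\big(|X^\perp|/\varrho-1\big)^2e^{-|X|^2/4},\qquad\mathbf d_i:=\min_{\cC}\mathbf d_{\cC}(i).
\]
By Lemma \ref{LM:real}(b) there is a positive $\bar\epsilon=o(1)$ such that $\mathbf d_i\le\bar\epsilon$ from $i=-8$ to the end of the given range.

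\begin{lemma}\label{LM:nonconc}
Suppose $\mathbf d_{\cC}(\tau)\le E$, with $E$ small. During $[\tau+6,\tau+10]$, in the region $|X|^2\le60|\ln E|$, the rescaled flow is the graph over $\cC$ of a function $v$ with $|\nabla^lv|\le C_lEe^{|y|^2/200}$.
\end{lemma}
\begin{proof}
Consider the MCF with slice $\Sigma_\tau$ at time $-1$, and put $g=|X^\perp|/\sqrt{2m|t|}-1$. Let $\mathbf n'$ be the axial part of the normal. We have
\[
(\partial_t-\Delta)|X^\perp|^2=-2m-2|\mathbf n'|^2,\qquad\big|\nabla|X^\perp|\big|^2\ge|\mathbf n'|^2.
\]
It follows that, where $|g|\le\frac12$,
\[
(\partial_t-\Delta)g=O\Big(\frac{|g|}{|t|}\Big)+\vartheta\,\frac{|\nabla g|^2}{1+g},\qquad0\le\vartheta\le1.
\]
For $|g|\le\frac14$ we have $\xi''\ge2|\xi'|$. For $|g|\ge\frac14$ the function $\xi$ is bounded below, and $|\nabla g|^2\lesssim1/|t|$. So $f=\xi(g)$ satisfies $(\partial_t-\Delta)f\le Cf/|t|$, the convex corner at $g=0$ being handled by approximation.

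Apply the weighted monotonicity formula, centered at a point $(X,t)$ of the flow with $e^{-11}\le|t|\le e^{-5}$, and then the Cauchy--Schwarz inequality:
\[
f(X,t)\lesssim\int_{\Sigma_\tau}f\,e^{-|Y-X|^2/4}\le E\Big(\int_{\Sigma_\tau}e^{|X|^2/2-|Y-2X|^2/4}\Big)^{1/2}\lesssim Ee^{|X|^2/4}.
\]
In rescaled variables the right side is at most $Ee^{|X|^2/500}$. So on a slightly larger region than the stated one, the flow lies in a thin neighborhood of $\cC$. The enclosed domain contains the origin, and its limits are convex by (F2). Hence it is smoothly close to the solid cylinder, first near the origin and then ball by ball along the axis. Interior parabolic estimates give the bounds on the derivatives.
\end{proof}

\subsection{The spectral decomposition}
Let $E_i:=\max_{i-8\le l\le i}\mathbf d_l+\bar\epsilon e^{-\beta i}$. Apply Lemma \ref{LM:nonconc} at time $i-7$ to the minimizing cylinder, and cut off $v$ near $|y|^2=50|\ln E_i|$. On $[i-1,i+2]$, in the Gaussian $L^2$ norm,
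\begin{align}\label{eq:graph}
v_\tau=\mathcal{L}v+\mathcal{Q}(v)+O(E_i^3),\qquad\mathcal{L}=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_{\Sp^m}+1.
\end{align}
Here $\mathcal{Q}$ is quadratic in the $2$-jet of $v$, and has norm $O(E_i^2)$. It equals $-v^2/2\varrho$ when $v$ does not depend on $\omega$. The cutoff contributes only $O(E_i^5)$.

The positive eigenvalues of $\mathcal{L}$ are $\frac12$ and $1$, and the negative ones are at most $-1/n$. The kernel is spanned by the rotations $y_a\omega_l$ and by the functions $\frac\varrho4(y\cdot By-2\tr B)$.

Rotate the cylinder by an angle $O(E_i)$, so that the rotational component of $v(i)$ becomes $O(E_i^2)$. This defines $\cC_i$. The pointwise bounds persist with $200$ replaced by $100$, and so does \eqref{eq:graph}. Let $B_i$ be the matrix of the other neutral component of $v(i)$, and let $a_i$ and $c_i$ be the norms of its unstable and stable components.

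The cylinders $\cC_i$ and $\cC_{i+1}$ differ by a rotation of size $O(E_i^2)$, which we use to transport the coordinates. It changes $v$ by a rotational mode plus $O(E_i^3)$. Therefore
\begin{align}\label{eq:modes}
\begin{split}
e^{1/2}a_i-CE_i^2&\le a_{i+1}\le e\,a_i+CE_i^2,\\
|B_{i+1}-B_i|&\le CE_i^2,\qquad c_{i+1}\le e^{-1/n}c_i+CE_i^2.
\end{split}
\end{align}
Also $a_i+b_i-CE_i^2\lesssim\mathbf d_i\lesssim a_i+b_i+c_i+E_i^2$.

Put $\zeta_i=b_i+\bar\epsilon e^{-\beta i}$ and $Y_i=a_i+\zeta_i$. As long as $Y_i$ stays below a small constant $\epsilon_1$, independent of $\epsilon$, we have
\begin{align}\label{eq:close}
E_i\lesssim Y_i,\qquad c_i\lesssim Y_i^2+\bar\epsilon e^{-\beta i}.
\end{align}
Indeed, suppose the first bound holds up to $i$. Then \eqref{eq:modes} gives $Y_{l+1}\ge e^{-2\beta}Y_l$ for $l\le i$. Since $4\beta<1/n$, summing the last inequality in \eqref{eq:modes} gives the second bound up to $i+1$. Hence $\mathbf d_l\le CY_l$ for $0\le l\le i+1$, where $C$ does not depend on the constant in the first bound if $\epsilon_1$ is small. This closes the induction. The argument is also valid beyond the given range of indices.

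\subsection{The unstable modes}
We claim that, for a large constant $C_1$ and for $\epsilon$ and $r$ as in the proposition,
\begin{align}\label{eq:unstable}
a_i\le C_1\zeta_i^2\quad\text{throughout the given range.}
\end{align}
If this fails at $i$, then by \eqref{eq:modes} and \eqref{eq:close} it fails at the later indices too, with $a_{l+1}\ge e^{2/5}a_l$. This continues until the first index $i_1$ with $Y_{i_1}\ge\epsilon_1$. It follows that
\begin{align}\label{eq:fast}
\mathbf d_{i_1}\ge c>0,\qquad E_{i_1-l}\lesssim e^{-l/5}\quad(0\le l\le i_1-i).
\end{align}
Since $Y_i=o(1)$, we have $i_1-i\to\infty$ as $\epsilon\to0$. Since $a_i\ge\bar\epsilon^2e^{-2\beta i}$, we have $i_1-i\le5\beta i+C(\epsilon)$. So the scale $s_0e^{-i_1/2}$ is at least $c(\epsilon)r^{3/4}$, which is much larger than $r$.

Take a sequence of such counterexamples with $\epsilon\to0$, and dilate at these scales. By (F2) we obtain an ancient noncollapsed flow that is singular at the space-time origin. By \eqref{eq:fast}, its rescaled flow converges exponentially to a cylinder as $\tau\to-\infty$.

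Du and Zhu \cite{DZ} proved that an ancient noncollapsed flow whose graph function over $\R^p\times\Sp^m$ is $o(1/|\tau|)$ on compact sets, as $\tau\to-\infty$, is a round shrinking cylinder or the product of $\R^{p-1}$ with a bowl soliton. The latter is never singular. So our limit is a cylinder centered at the origin, which contradicts $\mathbf d_{i_1}\ge c$. This proves \eqref{eq:unstable}.

\subsection{Proof of (\ref{eq:ode}) and (\ref{eq:normal})}
By \eqref{eq:close} and \eqref{eq:unstable}, $v$ differs from $\frac\varrho4(y\cdot B_iy-2\tr B_i)$ by $O(b_i^2+\bar\epsilon e^{-\beta i})$ in the Gaussian norm on $[i-1,i+2]$. Interior estimates then give \eqref{eq:normal}.

The neutral component of $(y\cdot By-2\tr B)^2$ is $8(y\cdot B^2y-2\tr B^2)$. We project \eqref{eq:graph} onto the quadratic modes, integrating by parts to remove derivatives from the remainder. The result is
\[
B_{i+1}=B_i-B_i^2+O(b_i^3+\bar\epsilon e^{-\beta i}).
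\]
Taking traces and summing gives $\sum b_i^2\lesssim\max b_i+\bar\epsilon=o(1)$. The total rotation of the cylinders is $O(\sum E_i^2)=o(1)$. \qed

\appendix
\section{Derivation of Equation (\ref{eq:h})}\label{app:eq}
The hypersurface is parametrized by $X=(z,h\omega+\nabla h)$, and $N=(-\partial_zh,\omega)$ is an outward normal. In an orthonormal frame $e_i$ of $\Sp^m$ we have $\nabla_iX=(0,\mathcal{R}_{ij}e_j)$. The vector fields $V_a=\partial_a-\mathcal{R}^{ij}(\nabla_jh_a)\nabla_i$ satisfy $V_aX=(e_a,h_a\omega)$.

The two families of tangent vectors are orthogonal to each other. Their Gram matrices are $\mathcal{R}^2$ and $\delta_{ab}+h_ah_b$. Moreover
\[
\nabla_iN\cdot\nabla_jX=\mathcal{R}_{ij},\qquad V_aN\cdot V_bX=-h_{ab}+\mathcal{R}^{ij}\nabla_ih_a\nabla_jh_b.
\]
Taking the trace gives $H|N|$, and \eqref{eq:h} is the identity $h_t=X_t\cdot N=-H|N|$.

\section{Proof of Lemma \ref{LM:pack}}\label{app:pack}
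It suffices to count the points of a $\rho$-separated subset $S$. We prove the following by induction on $q$. If $\operatorname{diam}S\le R$, and for each $x$ the interval $[\rho,R]$ is covered by $q$ short or flat intervals, then $\#S\le C_q(1+R/\rho)^{k-1}$. For $q=0$ we have $R<\rho$, and there is at most one point.

For $q\ge1$, let $r_x\in[\rho,R]$ be the lower endpoint of the interval containing $R$. The points for which this interval is short split into boundedly many sets of diameter at most $R/2\mathsf A$, and the induction hypothesis applies to each.

The other points split into boundedly many classes according to the position of $V$. For each class $S'$ there is one projection $\pi$ of rank $k-1$ such that, with $c=1/(2\mathsf A)$,
\[
|\pi(y-x)|\ge c\,(|y-x|-r_x)\quad\text{for }x,y\in S'.
\]
The function $\hat r(x)=\min_{y\in S'}(r_y+|x-y|)$ is $1$-Lipschitz, and $\rho\le\hat r(x)\le r_x$. Choose $x_i\in S'$ so that, with $\hat r_i=\hat r(x_i)$, the balls $\B(x_i,\hat r_i/10)$ are disjoint and the balls $\B(x_i,\hat r_i/2)$ cover $S'$. Using the point that attains $\hat r_i$, we get
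\[
|\pi(x_j-x_i)|\ge c|x_j-x_i|-2\hat r_i.
\]

Suppose that $\hat r_i\le\hat r_j$, and that $\B(\pi x_i,c\hat r_i/4)$ meets $\B(\pi x_j,c\hat r_j/4)$. Since $\hat r_j\le\hat r_i+|x_i-x_j|$, we obtain $|x_i-x_j|\le5\hat r_i/c$, and $\hat r_j$ is comparable to $\hat r_i$. So the projected balls have bounded overlap, and $\sum\hat r_i^{k-1}\lesssim R^{k-1}$.

On $S'\cap\B(x_i,\hat r_i/2)$ we have $r_x\ge\hat r_i/2$. Divide this set into boundedly many sets of diameter at most $\hat r_i/4$, apply the induction hypothesis to each, and sum over $i$. \qed

\section{Proof of Lemma \ref{LM:pde}}\label{app:pde}
The linear part of \eqref{eq:v} is a real uniformly parabolic operator. So (a) follows from the Schauder estimates and the contraction mapping theorem.

In (b), $w$ solves a linear equation whose coefficients are a small perturbation of these. Multiply $w$ by a cutoff function that varies only for $a-1\le|z|\le a$, and by a smooth weight comparable to $\exp(-(|z|-a/2)^+)$. The Schauder estimate for the product is the assertion.

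For (c) and (d) we follow \cite{An}. Let $v$ be defined on $\B(0,a')$, where $a'=a_0$ in case (c). Cut it off outside $\B(0,\frac34a')$. The result $\bar v$ solves \eqref{eq:v} on $\R^k$, with a source of size $O(\|v\|_{a'})$ that vanishes on that ball.

Let $\phi$ be supported in $\B(0,a'/2)$, with $\phi(0)=1$ and derivatives $O(1/a')$. In case (c) put $\chi\equiv1$. In case (d) let $\chi(t)$ increase from $0$ to $1$ on $I$. For real $\zeta$, the function
\[
v^\zeta(z,\omega,t):=\bar v\big(z+\chi(t)\phi(z)\zeta,\omega,t\big)
\]
solves an equation with the same source. Its coefficients and its initial value extend holomorphically to complex $\zeta$, with $|\zeta|<1$ in case (c) and $|\zeta|<a$ in case (d).

For $a'$ large, the new equation in case (c) is a small perturbation of \eqref{eq:v}. In case (d) there is also a first order term of size $O(a)$. The linear problem is then still solvable, with a constant $C(a)$, and $\mathcal{N}$ is quadratic because $P=T=0$. In both cases the contraction mapping theorem gives a small solution that is holomorphic in $\zeta$. By uniqueness it equals $v^\zeta$ for real $\zeta$. Its value at $z=0$, as a function of $\zeta$, is the desired extension. \qed

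\end{document}
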